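\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\G}{\mathcal G}
\newcommand{\Hs}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathsf T}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\title{Stable blow-up for strictly hyperbolic Kirchhoff equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the life span of solutions to
$$u''+m(|A^{1/2}u|^2)Au=0,\qquad u(0)=u_0,\quad u'(0)=u_1,$$
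for a class of operators that includes the string with fixed ends and the Laplacian on $\mathbb T^d$.

Data with a global solution are known to be abundant. They form a residual set, and every smooth datum is the sum of two of them.

We show that blow-up can nevertheless be stable. We construct a smooth $m$, arbitrarily close to $1$, and a smooth datum whose solution blows up in finite time, and continues to do so after any small perturbation in a space containing all Gevrey classes.

We also find a centered Gaussian measure on smooth data, with full support, for which blow-up has positive probability. Thus global existence is generic in category, but need not be almost sure.

\medskip\noindent
{\bf Mathematics Subject Classification 2020:} 35L72, 35L90, 35B44, 35R60.
\end{abstract}

\section{Introduction}

Throughout this paper $A$ is a nonnegative self-adjoint operator on a separable real Hilbert space $H$, with norm $|\cdot|$ and scalar product $\langle\cdot,\cdot\rangle$. The function $m$ is smooth on $[0,+\infty)$ and bounded below by a positive constant. We are interested in the problem
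\begin{equation}\label{K}
u''(t)+m\bigl(|A^{1/2}u(t)|^2\bigr)Au(t)=0,\qquad u(0)=u_0,\quad u'(0)=u_1 .
\end{equation}
The model case is Kirchhoff's equation for a string with fixed ends,
\begin{equation}\label{string}
u_{tt}-m\Bigl(\int_0^\pi u_x^2\,dx\Bigr)u_{xx}=0,\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}

Local solutions exist for data in $D(A^{3/4})\times D(A^{1/4})$ (see \cite{AP}). The classical global existence results cover three situations.
\begin{enumerate}
\item[(G1)] The data are analytic or quasi-analytic \cite{Be,DS,Ni}.
\item[(G2)] The nonlinearity is Pokhozhaev's \cite{Po}, or the data are small and the equation is dispersive \cite{GH}.
\item[(G3)] The data have large spectral gaps \cite{Ma1,Ma2,Hi,GGgap}.
\end{enumerate}
For long-time results with small data on compact domains we refer to \cite{BH,BGGH,LX}.

The spectral gap theory was started by Manfrin, and extended by Ghisi and Gobbino \cite{GGgap} to degenerate equations with continuous $m$. It shows that the set of global data is large in the following sense.
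\begin{enumerate}
\item[(M)] Every sufficiently regular datum is the sum of two data with a global solution.
\end{enumerate}
More is true. The life span is lower semicontinuous \cite{GGage}, and therefore the global data form a residual set (Proposition~\ref{prop:baire}). In particular no open set of Sobolev data can consist of solutions that blow up.

In the opposite direction, Ghisi and Gobbino \cite{GGroad,GGbill} constructed a smooth $m$ with a heteroclinic connection between two simple modes. They deduced a blow-up example for an abstract equation with an external force. That solution follows infinitely many connections between hyperbolic orbits, and each passage is adjusted by the force.

All this suggests that a singularity requires infinitely many coincidences, so that a datum chosen at random should have a global solution. In this paper we show that this is false.

In Theorem~\ref{thm:main} we construct a smooth $m$ and a smooth datum for the unforced problem (\ref{K}) such that \emph{all} nearby data, in a topology weaker than every Gevrey topology, blow up in finite time. Neither phases nor amplitudes have to be tuned. In Theorem~\ref{thm:gauss} we obtain blow-up with positive probability for a Gaussian measure with full support. We know of no earlier stability result for singularities of Kirchhoff equations.

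The construction works as follows. The function $m$ equals $1$ except in a sequence of short intervals that accumulate at a point. The low frequencies act as a clock, which drives $|A^{1/2}u|^2$ through these intervals. During the $j$-th crossing a wave packet of frequency $\lambda_j$ transfers a fixed fraction of its energy to a tiny packet of much higher frequency $\lambda_{j+1}$. Two mechanisms make this robust.
\begin{itemize}
\item The clock sweeps slowly through a resonance. The new packet is captured whatever its phase, and over a wide range of initial sizes. Its final energy is determined by a conservation law.
\item Each packet consists of two bumps. Its contribution to $|A^{1/2}u|^2$ oscillates when it is created, and once more during the next crossing. Afterwards, by finite speed of propagation, its contribution is almost constant and does not disturb the clock.
\end{itemize}

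Several ideas come from elsewhere. Amplification by an oscillating propagation speed goes back to \cite{CDS}. A cascade of two-mode transfers is the strategy of \cite{GGroad}. Designing a nonlinearity as a sequence of gates is in the spirit of \cite{Tao}. The first mechanism above is known as parametric autoresonance \cite{Ne,KM,KG}, and the second is modelled on the plasma echo \cite{GOM}. We prove all the statements about these mechanisms that we use.

Section~\ref{sec:prelim} contains the functional setting and the local theory. The results are stated in section~\ref{sec:main} and proved in section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We assume that $H$ has an orthonormal basis of eigenvectors $e$ of $A$, with $Ae=\xi_e^2e$ and $\xi_e\ge0$, and that
\begin{equation}\label{spec}
\text{for every integer $k\ge1$ the basis contains a vector $e_k$ with $Ae_k=k^2e_k$.}
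\end{equation}
This holds for (\ref{string}), and for the Laplacian on $(\mathbb R/2\pi\mathbb Z)^d$ for every $d\ge1$.

We write $\mathbf u=(u_0,u_1)$, and we set $\Hs_\alpha=D(A^{\alpha+1/2})\times D(A^\alpha)$ and $\Hs_\infty=\bigcap_\alpha\Hs_\alpha$. Let $\varphi(\xi)=\exp\sqrt{\log(1+\xi)}$, and let $\G$ be the Hilbert space of pairs such that
$$\|\mathbf u\|_\G^2=\sum_e\bigl((1+\xi_e^2)\langle u_0,e\rangle^2+\langle u_1,e\rangle^2\bigr)e^{\varphi(\xi_e)}<+\infty .$$
We have $\G\subseteq\Hs_\infty$. Since $\varphi$ grows more slowly than any power, the Gevrey spaces of every order and radius embed continuously in $\G$.

\begin{thmbibl}[see \cite{AP,GGage}]\label{thm:local}
For every $\mathbf u\in\Hs_{1/4}$ problem (\ref{K}) has a unique maximal solution with $(u,u')\in C^0([0,T(\mathbf u));\Hs_{1/4})$. If $T(\mathbf u)<+\infty$, the solution is unbounded in $\Hs_{1/4}$. If $\mathbf u\in\Hs_\alpha$ with $\alpha\ge1/4$, the solution is continuous with values in $\Hs_\alpha$. The life span $T$ is lower semicontinuous on $\Hs_{1/4}$.
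\end{thmbibl}

\begin{prop}\label{prop:baire}
Let $X$ be $\G$, or $\Hs_\alpha$ with $1/4\le\alpha\le\infty$. Then $\{T=+\infty\}$ is a dense $G_\delta$ subset of $X$.
\end{prop}

\begin{proof}
Each set $\{T>N\}$ is open. It contains the data with finitely many components, which are dense and have a global solution by energy conservation.
\end{proof}

\section{Main result}\label{sec:main}

\begin{thm}[Stable blow-up]\label{thm:main}
Assume (\ref{spec}). Let $\mathbf v^*\in\G$ satisfy $\langle Av_0^*,v_1^*\rangle>0$, let $r\in\mathbb N$, and let $\varepsilon\in(0,1/2)$.

Then there exist $m\in C^\infty([0,+\infty))$, $\mathbf w\in\Hs_\infty$ and $\rho>0$ such that
$$\|m-1\|_{C^r}\le\varepsilon,\qquad\|\mathbf w\|_{\Hs_0}\le\varepsilon,$$
and
$$T(\mathbf w+\mathbf v)\le\varepsilon\qquad\text{for every $\mathbf v\in\G$ with }\|\mathbf v-\mathbf v^*\|_\G\le\rho .$$
\end{thm}

\begin{thm}[Blow-up with positive probability]\label{thm:gauss}
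For the same $m$ there is a centered Gaussian measure $\mathbb P$ on $\Hs_\infty$, with full support, such that $\mathbb P(T\le\varepsilon)>0$.

Among Gaussian measures with full support that are not required to be centered, this probability can be made arbitrarily close to $1$.
\end{thm}

\begin{rmk}
These forms of stability cannot be improved in the obvious ways. By Proposition~\ref{prop:baire}, the datum $\mathbf w$ cannot belong to $\G$, and the ball of $\G$ cannot be replaced by an open subset of $\Hs_\infty$. Moreover $\{T>\varepsilon\}$ is open and nonempty, so that $\mathbb P(T\le\varepsilon)<1$ for every measure with full support.
\end{rmk}

\begin{rmk}
The equation is odd in $u$. Hence every $\mathbf v\in\G$ with $\|\mathbf v\|_\G\le\rho$ is the sum of the two data $\mathbf w+\mathbf v^*+\mathbf v$ and $-\mathbf w-\mathbf v^*$, both of which blow up. This is a counterpart of (M).
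\end{rmk}

\begin{rmk}
The function $m$ is constructed and is not monotone, and the Gaussian measure is adapted to it. We do not decide whether blow-up can be stable for $m(\sigma)=1+\sigma$. Nor do we treat Gaussian Fourier series whose variances are a power of the frequency.
\end{rmk}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

\paragraph{The linear equation}
Let $c=1+q$ be a function of class $C^1$ with $|q|\le1/2$. If $u''+\xi^2cu=0$, then $z=\xi u-iu'$ satisfies $z'=i\xi z+i\xi q\Rea z$. Hence
$$z(t)=a\,z(s)+b\,\overline{z(s)},\qquad|a|^2-|b|^2=1,$$
where $a$ and $b$ are functions of $(\xi;t,s)$. We call $\T$ the matrix with rows $(a,b)$ and $(\bar b,\bar a)$. On an interval where $q=0$ we have $a=e^{i\xi(t-s)}$ and $b=0$.

The quantities $S=|z|^2$ and $B=z^2$ solve the linear system
\begin{equation}\label{SB}
S'=\xi q\Ima B,\qquad B'=i\xi(2+q)B+i\xi qS .
\end{equation}
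Every solution of (\ref{SB}) satisfies $(S+\Rea B)'=-2\xi\Ima B$ and
\begin{equation}\label{split}
S(t)+\Rea B(t)=S(s)|a+\bar b|^2+\Rea\bigl(B(s)(a+\bar b)^2\bigr).
\end{equation}
The solution equal to $(1,0)$ at time $s$ is $(|a|^2+|b|^2,2ab)$.

We also use $\tilde z=c^{1/4}\xi u-ic^{-1/4}u'$, which satisfies $\tilde z'=i\xi\sqrt c\,\tilde z+\frac{c'}{4c}\overline{\tilde z}$. Its coefficients are denoted by $\tilde a,\tilde b,\tilde\T$. The variables $z$ and $\tilde z$ differ by $O(|qz|)$. From the two equations,
\begin{equation}\label{crude}
\log\|\T\|\le|\xi|\int_s^t|q|,\qquad\log\|\tilde\T\|\le\int_s^t|c'| .
\end{equation}

\begin{lemma}\label{lem:lin}
Fix $\xi$ and an interval $[s,\bar t]$.
\begin{enumerate}
\item[(1)] Let $\kappa(t)=\frac{c'}{4c}\exp(-2i\xi\int_s^t\sqrt c)$, $G(t)=\int_s^t\kappa$, $G^*=\sup|G|$ and $P=1+\int|\kappa|$. If $PG^*\le1/2$, then
$$|\tilde b(t,s)|\le2G^*,\qquad|\tilde b(t,s)|\le2|G(t)|+2P(G^*)^2 .$$
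\item[(2)] Let $a(t)=a(t,s)$, and assume that $|a(t_1)|\le M|a(t_2)|$ whenever $t_1\le t_2$. Then
$$\|\T(t_2,t_1)\|\le M^2\Bigl(1+|\xi|\int|q|\Bigr)\frac{|a(t_2)|}{|a(t_1)|}\qquad\text{for }t_1\le t_2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
After removing a phase, $\tilde a'=\kappa\overline{\tilde b}$ and $\tilde b'=\kappa\overline{\tilde a}$. Thus $\tilde b=G\overline{\tilde a}-\int G\bar\kappa\tilde b$. Since $|\tilde a|\le1+|\tilde b|$, statement (1) follows.

For (2) we observe that $|(b/a)'|=|\xi q|/(2|a|^2)$ and
$$b(t_2,t_1)=a(t_1)a(t_2)\bigl[(b/a)(t_2)-(b/a)(t_1)\bigr].$$
It remains to use $\|\T\|\le1+2|b|$.
\end{proof}

\paragraph{Two sources of cancellation}
The \emph{spectrum} of a function of $\xi$ is the set of $x$ that occur when it is written as a superposition of the functions $e^{i\xi x}$. The coefficients $a$ and $b$ are bounded for real $\xi$, and are entire of exponential type at most $2|t-s|$. By the Paley--Wiener theorem their spectrum lies in $[-2|t-s|,2|t-s|]$. By Poisson's formula, a Schwartz function whose spectrum avoids $2\pi\mathbb Z$ has sum zero over the integers.

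Given $\tau>0$, let $\delta F(t)=F(t)-F(t-\tau)$. A change of variable gives
\begin{equation}\label{shift}
|1-e^{i\omega\tau}|\,\Bigl|\int_{t_1}^{t_2}F(t)e^{i\omega t}dt\Bigr|\le\int_{t_1}^{t_2}|\delta F|+2\tau\sup|F| .
\end{equation}

\subsection{Capture into resonance}

Let $\mu=10^{-20}$ and $\gamma=\sqrt{2\mu-\mu^2}$, so that $1-\sqrt{1-\gamma^2}=\mu$. For every even $n\ge4$ we fix $f=f_n\in C_c^\infty((-2,2))$ such that
\begin{itemize}
\item $f'\le1/10$ outside $(-1,1)$, and $f'(-1/2)\ge1/2$;
\item $f''>0$ on $[-1,-1/4]$, and $f^{(n)}<0$ on $[-1,-1/2]$;
\item $f$ is a cubic polynomial on $[-1/4,1]$.
\end{itemize}
To obtain $f$, start from $f'=1-y^2$ on $[-1,1]$. Add a small multiple of a function that vanishes on $[-1/4,1]$ and has a negative derivative of order $n-1$ on $[-1,-1/2]$. Then extend $f'$ with integral zero.

Let $F$ be a primitive of $f$. For $D\ge1$ and $w_0,w_1\in\mathbb C$ we set
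$$Y_\theta=y+\frac1{2D}\Rea(w_0e^{i\theta}+w_1e^{in\theta}),\qquad\Psi=f(Y_\theta),\qquad\Phi=\frac{8D^2}{2\pi}\int_0^{2\pi}F(Y_\theta)\,d\theta,$$
and $\Phi_0=\partial\Phi/\partial\bar w_0$, $\Phi_1=\partial\Phi/\partial\bar w_1$. Consider the system, with independent variable $y$,
\begin{equation}\label{avg}
\begin{aligned}
w_0'&=i\omega w_0-\tfrac{2i\Lambda}{n}x_0\Phi_0,& x_0'&=-\tfrac{2\Lambda}{n}\Ima(w_0\overline{\Phi_0}),\\
w_1'&=i(n\omega-\Lambda/4)w_1-2i\Lambda x_1\Phi_1,\qquad& x_1'&=-2\Lambda\Ima(w_1\overline{\Phi_1}),
\end{aligned}
\end{equation}
where $\omega(y)$ is any real continuous function.

\begin{lemma}\label{lem:capture}
There is $C_n$ with the following property. Let $D\ge C_n$, $D^{20n}\le\Lambda\le9D^{20n}$ and $\epsilon=D^{-200n}$. Let $C^1$ functions with $|w_0|\le x_0\le2$ and $|w_1|\le x_1\le2$ solve (\ref{avg}) on $[-3,3]$, up to errors bounded by $\epsilon$ in the first line and by $\epsilon x_1$ in the second. Assume that $x_1(y)\ge x_1(-3)/2$ for every $y$, and that at $y=-3$
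$$0.9\le x_0\le1.1,\qquad\gamma/2\le|w_0|/x_0\le2\gamma,\qquad e^{-D}\le x_1\le\epsilon .$$
Let $x_*$ be the value of $x_0-\sqrt{x_0^2-|w_0|^2}$ at $y=-3$. Then
$$|x_1(3)-x_*|\le C_n/D,\qquad x_1(y')\le\Lambda^2x_1(y)\quad\text{for }y'\le y .$$
\end{lemma}

\begin{proof}
Constants depend only on $n$, and $o(1)$ refers to $D\to\infty$. We write
$$x=x_1,\quad r=|w_1|,\quad R=|w_0|,\quad X=\Rea(\bar w_0^nw_1)=R^nr\cos\psi,\quad g=D^{1-n}.$$

We replace $F$ by its Taylor polynomial of degree $300n$ at $y$. This at most doubles the errors. Now $\Phi$ is a polynomial, invariant under conjugation and under $(w_0,w_1)\mapsto(e^{i\alpha}w_0,e^{in\alpha}w_1)$. It is therefore a polynomial $\Phi(y,R^2,r^2,X)$. Up to a function of $y$ alone,
$$\Phi=\tfrac12f'(y)(R^2+r^2)+O(1/D),\qquad\Phi_X=g\bigl(c_nf^{(n)}(y)+O(1/D)\bigr),$$
with $c_n>0$. These expansions can be differentiated. For $y\in[-1/4,1]$ we have $\Phi_X=0$.

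The exact system preserves $x_0+x$, $x_0^2-R^2$ and $x^2-r^2$. It changes $x/4+\Phi$ only through the explicit dependence on $y$. Let $e$ and $e_*^2$ be the initial values of the first two invariants. Taking the errors into account,
$$x_0=e-x+O(\epsilon),\qquad R^2=(e-x)^2-e_*^2+O(\epsilon),\qquad x^2-r^2=O(\epsilon).$$
In particular $x\le x_*+O(\epsilon)<1/100$. Set
$$\E=\Phi(y,R^2+2x_0x+x^2,0,0)-\Phi(y,R^2,r^2,X)-x/4 .$$
This expression vanishes when $(x,w_1)=0$, so the errors change its derivative only by $O(\epsilon x)$. Thus
\begin{equation}\label{E}
\E=f'N-x/4+O(x/D),\qquad\E'=f''N+O(x/D),\qquad|x'|\le C\Lambda x,
\end{equation}
where $N=x_0x+(x^2-r^2)/2$ lies between $0.88x$ and $1.11x$.

Let $\E^0(y,x,\psi)$ be obtained from $\E$ by setting $r=x$, $x_0=e-x$ and $R^2=(e-x)^2-e_*^2$. Since $n$ is even, it is a polynomial in $x$ and $\cos\psi$. Let $h(y,x)$ be obtained by setting in addition $X=0$, and let $P(y,x)=\E^0(y,x,0)$. Both $h$ and $P$ equal $f'(y)(ex-x^2)-x/4+O(1/D)$, and both vanish at $x=0$. Along the solution,
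\begin{equation}\label{Eh}
\E=h(y,x)+O(g),\qquad\E'=h_y(y,x)+O(g).
\end{equation}
For $y\in[-1,-1/2]$ we have
$$W:=P-\E^0=g\,xR^n(1-\cos\psi)\,k(y,x,\cos\psi),$$
where $k\asymp1$ has bounded derivatives. Let $y_c\in(-1,-1/2)$ solve $P_x(y_c,0)=0$. For $y\in[y_c,-1/4]$ and $0\le x\le1/100$ we have $P_{xx}\asymp-1$ and $P_{xy}\asymp1$. Finally, let $\delta_0=D^{-5n}$ and $\delta_1=D^{-4n}$.

\step{Entrance}
On $[-3,-1]$, (\ref{E}) gives $-\E\asymp x$ and $|\E'|\le Cx$. Hence $x\asymp x(-3)$.

On $[-1,-1/4]$ we have $\E'\ge x/C$, so that
$$Cx(y)\ge\E(y)\ge-Cx(-3)+C^{-1}\int_{-1}^yx .$$
Since $|x'|\le C\Lambda x$ and $x\ge x(-3)/2$, we obtain $x(y')\le C\Lambda x(y)$ for $y'\le y\le-1/4$.

\step{Ignition}
Write $\E^0=x(\chi(y)+\kappa(y)\cos\psi)+O(x^2)$. On $J=[y_c+\delta_0/2,y_c+\delta_0]$ we have $\kappa\asymp g$ and $\kappa-|\chi|\asymp\delta_0$. Let $Z=w_1\bar w_0^n/R^n$. Linearizing (\ref{avg}) in $(x,w_1)$, we find for small $x$
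$$x'=\Lambda\kappa\Ima Z+O(\Lambda x(x+\epsilon)),\qquad Z'=i\Lambda(\chi Z+\kappa x)+O(\Lambda x(x+\epsilon)).$$

Suppose that $x\le\delta_0/D$ on a subinterval of $J$ of length $\ell=D^2/(\Lambda\sqrt{g\delta_0})$. There $(\Ima Z)'\ge\Lambda\delta_0x/C$. If $\Ima Z\ge0$ at the midpoint, then it remains nonnegative, and $x+\sqrt{g/\delta_0}\,\Ima Z$ grows at a rate at least $\Lambda\sqrt{g\delta_0}/C$. It is thus multiplied by $e^{D^2/C}$, which is impossible because $x\ge e^{-D}/2$. If $\Ima Z\le0$ at the midpoint, the same argument applies backwards.

Hence $x$ exceeds $\delta_0/D$ somewhere in each such subinterval, and its integral there is at least $\delta_0/(CD\Lambda)$. Summing over $J$,
$$\E(y_c+\delta_0)\ge C^{-1}\delta_0^2\sqrt{g\delta_0}\,D^{-3}-C\epsilon\ge\delta_0^3 .$$

It follows that $\E\ge\delta_0^3\gg1/\Lambda$ and $x\ge\delta_0^3/C$ on $[y_c+\delta_0,-1/4]$. On this interval $r=x+O(\epsilon\delta_0^{-3})$. As long as $R^2\ge1/(CD)$, system (\ref{avg}) therefore gives
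\begin{equation}\label{red}
\E=\E^0+O(\Lambda^{-5}),\qquad\E'=\E^0_y+O(\Lambda^{-5}),\qquad\psi'=\Lambda\E^0_x+O(\Lambda^{-5}).
\end{equation}

\step{Capture}
Let $y_c+\delta_0\le y\le y_c+\delta_1$. By (\ref{Eh}), the positivity of $\E$ implies $x\le C\sqrt g$, so (\ref{red}) applies. Since $\E^0>0$, we then get $x\le C\delta_1$ and $\cos\psi\ne-1$. We take $\psi\in(-\pi,\pi)$.

Let $p_1=P_{xy}(y_c,0)$ and $p_2=-P_{xx}(y_c,0)$. In this region
$$\E^0_y=p_1x(1+O(g)),\qquad\E^0_x=\frac{\E^0}x-\frac{p_2x}2(1+O(g)).$$
Consequently
$$\Bigl(\E+\frac{p_1\psi}{p_2\Lambda}\Bigr)'=p_1\Bigl(\frac x2+\frac{\E}{p_2x}\Bigr)(1+o(1))\ge(1-o(1))\,p_1\sqrt{2\E/p_2}.$$
The term containing $\psi$ is $o(\E)$. Integrating, we find
$$\E(y_c+\delta_1)\ge(1-o(1))\frac{p_1^2\delta_1^2}{2p_2}=(1-o(1))\max_xP(y_c+\delta_1,x).$$

\step{Transport}
Let $x_e(y)$ be the maximum point of $P(y,\cdot)$, so that $\nu=x_e'\asymp1$. Let $y_2<-1/2$ solve $x_e(y_2)=x_*-1/D$. Set $U=P(y,x_e)-P(y,x)$. It is the product of $(x-x_e)^2$ and a smooth function comparable to $1$.

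On $[y_c+\delta_1,y_2]$ assume for the moment that
\begin{equation}\label{trap}
|x-x_e|\le\min\{x_e/3,\,1/(2D)\},\qquad|\psi|<\pi .
\end{equation}
Then (\ref{red}) holds. For a suitable constant $C_1$, the function
$$\mathcal D=P(y,x_e)-\E-\nu\psi/\Lambda+C_1/\Lambda$$
is at least $U+W+1/\Lambda$. Since $R$ is decreasing in $x$,
$$\mathcal D'=(\partial_y+\nu\partial_x)(U+W)+O(1/\Lambda)\le C\mathcal D+\frac{\nu W}x\le\Bigl(C+\frac{3x_e'}{2x_e}\Bigr)\mathcal D .$$
Initially $\mathcal D=o(\delta_1^2)$ and $x_e\asymp\delta_1$. Hence $\mathcal D=o(\delta_1^{1/2}x_e^{3/2})$.

This yields $|x-x_e|=o(\min\{x_e,D^{-n}\})$. It also excludes $|\psi|=\pi$, where $W\ge gD^{-n/2}x_e/C$. Thus (\ref{trap}) holds up to $y_2$.

\step{Release and exit}
Let $\bar x=x_*-2/D$. At $y_2$ we have $\E-h(y,\bar x)\ge D^{-2}/C$. By (\ref{Eh}), the derivative of this difference on $[y_2,-1/4]$ is at least $-Cg$ as long as $x\ge\bar x$. The difference would be $O(g)$ if $x=\bar x$. Since $g\le D^{-3}$, we conclude that $x>\bar x$ up to $y=-1/4$.

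On $[-1/4,1]$ we have $x'=O(\epsilon)$, because $\Phi_X=0$.

On $[1,3]$ we have $h_x\le-1/8$. By (\ref{Eh}), the function $\mathcal F=\E-h(y,x(1))$ satisfies $|x-x(1)|\le C(|\mathcal F|+g)$ and $|\mathcal F'|\le C(|\mathcal F|+g)$. Hence $x=x(1)+O(g)$.

Therefore $x=x_*+O(1/D)$ on $[-1/4,3]$, and both conclusions follow.
\end{proof}

We enlarge $C_n$ so that $C_n\ge n+\|f_n\|_{C^n}$ and, for $|w_0|,|w_1|\le2$,
\begin{equation}\label{fourier}
\Bigl|\int_0^{2\pi}\partial_\theta\Psi\,e^{-ip\theta}d\theta\Bigr|\le C_nD^{-99n}\qquad\text{for all integers }p\ge100n^2 .
\end{equation}
To see (\ref{fourier}), replace $f'$ by its Taylor polynomial of degree $99n-1$. Then $\partial_\theta\Psi$ becomes a trigonometric polynomial of degree at most $99n^2$.

\subsection{The construction}

By rescaling $u$ and the argument of $m$, we may assume that $2\langle Av_0^*,v_1^*\rangle=1$.

\paragraph{Parameters}
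Let $s_j=100^{-j}$, $E_j=\mu^j=s_j^{10}$ and $Q_j=\exp(\log^2j)$. Given a nondecreasing sequence of even integers $\nu_j\ge4$ that tends to infinity, set $\Lambda_j=D_j^{20n_j}$, where
$$(n_j,D_j)=(100\nu_j,\,j^3)\quad\text{for odd }j,\qquad(n_j,D_j)=(\nu_j,\,\Lambda_{j-1})\quad\text{for even }j .$$
We let $\nu_j$ grow so slowly that $C_{n_j}\le j$ and $\Lambda_j^3\le Q_j$ for large $j$. Set $d_j=D_jE_j$ and $\Delta_j=\lceil\Lambda_j/d_j\rceil$.

Let $j_0$ be large. For $j\ge j_0$ we define
$$\lambda_{j_0}=n_1\cdots n_{j_0-1},\qquad\lambda_{j+1}=n_j\lambda_j-\Delta_j,\qquad\eta_j=\frac{32D_j\Delta_j}{n_j\lambda_j}.$$
Then $\lambda_j\asymp n_1\cdots n_{j-1}$ and $j\ll\log\lambda_j\ll j^2$. In particular $1/E_j$, $Q_j$ and $\Delta_j$ are all $\lambda_j^{o(1)}$. Moreover $\lambda_j\le\lambda_l^{1/8}$ if $j\le l/9+1$, and $\lambda_l\le\lambda_j^{1.1}$ implies $j\ge l/2$.

From now on constants are independent of $j$, of $j_0$, and of the admissible data defined below. Inequalities that hold for large $j$ therefore hold for all $j\ge j_0$.

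\paragraph{The nonlinearity}
Let $L_{j_0-1}=|A^{1/2}v_0^*|^2$ and $L_{j+1}=L_j+s_j$. We set
$$m(\sigma)=1-\sum_{j\ge j_0}\eta_jf_{n_j}\Bigl(\frac{\sigma-L_j}{d_j}\Bigr).$$
The supports are disjoint. For each fixed $r$, the $C^r$ norm of the $j$-th term is at most $\lambda_j^{-1+o(1)}$. Hence $m$ is smooth, and $\|m-1\|_{C^r}$ is small when $j_0$ is large.

\paragraph{The wave packets}
We fix a real compactly supported function $\phi$ with $|\hat\phi(\xi)|\le Ce^{-\sqrt{|\xi|}}$. We require that $\mathcal A(x)=\int\phi(x')\phi(x'+x)\,dx'$ satisfies
\begin{equation}\label{auto}
\mathcal A(0)=1,\quad\mathcal A(x)=\gamma\ \text{ if }|x-2|\le10^{-4},\quad\operatorname{supp}\mathcal A\subseteq\{0,\pm2\}+[-10^{-3},10^{-3}].
\end{equation}
For instance, take a Gevrey bump supported within distance $5\cdot10^{-4}$ of the point $2$ and constant within distance $3\cdot10^{-4}$. Add a suitable small multiple of a bump supported in $[-10^{-4},10^{-4}]$, and normalize.

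For $l\ge j_0$ let $\K_l=\{k\in\mathbb Z:|k-\lambda_l|\le s_l^{-2}\}$. Given real numbers $g_l$, we set
$$\zeta_k=g_lN_l\,i^k\,\hat\phi\bigl(s_{l-1}(k-\lambda_l)\bigr)\qquad(k\in\K_l),$$
where $N_l>0$ is such that $\sum_{\K_l}|\zeta_k|^2=g_l^2e^{-l^2}$. Let $a_0>b_0>0$ satisfy $a_0^2-b_0^2=1$ and $(a_0^2+b_0^2)e^{-j_0^2}=E_{j_0}$.

We define $\mathbf w$ through its coordinates $z_k=k\langle w_0,e_k\rangle-i\langle w_1,e_k\rangle$. They equal $a_0\zeta_k+b_0\bar\zeta_k$ on $\K_{j_0}$, and $\zeta_k$ on the other bands. All remaining coordinates vanish.

The datum $\mathbf w+\mathbf v$ is called \emph{admissible} if
\begin{equation}\label{adm}
\|\mathbf v-\mathbf v^*\|_\G\le\rho,\qquad|g_{j_0}^2-1|\le1/20,\qquad e^{-l^2}\le|g_l|\le l\quad(l>j_0).
\end{equation}
Here $\rho>0$ is small, depending on $j_0$. In this case $\mathbf w\in\Hs_\infty$, and its norm in $\Hs_0$ is small when $j_0$ is large. Both theorems will follow from the next statement.

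\begin{prop}\label{prop:key}
If $j_0$ is large, every admissible datum has life span at most $T_0=2s_{j_0-1}$.
\end{prop}

\subsection{The induction}

Assume by contradiction that the life span exceeds $T_0$. Then $\sigma(t)=|A^{1/2}u(t)|^2$ and $c=1+q=m(\sigma)$ are smooth on $[0,T_0]$. Every component of $u$ solves the linear equation with this coefficient.

For $k\in\K_l$, let $(S_k,B_k)$ solve (\ref{SB}) with $\xi=k$ and initial value $(|\zeta_k|^2,0)$. For $l=j_0$ we use instead the initial value $|\zeta_k|^2(a_0^2+b_0^2,2a_0b_0)$, and we regard $(a_0,b_0)$ as the effect of a window of length zero at time $t'_{j_0-1}=0$. We set
$$\sigma_l=\frac12\sum_{k\in\K_l}(S_k+\Rea B_k).$$

We are going to construct consecutive \emph{windows} $I_j=[t_j,t_j']$, for $j\ge j_0$, such that $c=1$ between them. In the window $I_j$, packet $j$ is the \emph{pump} and packet $j+1$ is the \emph{target}. Packet $l$ is \emph{dormant} until time $t_{l-1}$, and \emph{spent} from time $t_{l+1}$ on.

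For a spent packet let $S_k^*=S_k(t_{l+1})$. Let $(\hat S_k,Y_k)$ be the solution of (\ref{SB}) equal to $(1,0)$ at time $t_{l+1}$. We use the norm
$$\|Y\|_l^2=\sum_{k\in\K_l}S_k^*|Y_k|^2 .$$

With $\ell_{j-1}=t_j-t_{j-1}'$, the properties to be proved by induction on $j$ are the following.
\begin{enumerate}
\item[(P1)] $|\ell_{j-1}-s_{j-1}|\le10^{-5}s_{j-1}$, $\ |I_j|\le7d_j$, and $\int_{I_j}(|c'|+\lambda_j|q|)\le Q_j$.
\item[(P2)] For $l\ge j+2$ and $k\in\K_l$, we have $|b(k;t_j',t_j)|\le\Lambda_j^{-2}$ if $\lambda_l\le\lambda_j^{1.1}$, and $|b(k;t_j',t_j)|\le\lambda_j^{2.1}\lambda_l^{-2}$ otherwise.
\item[(P3)] For $l<j$, we have $\lambda_l^{5/2}\|Y(t_j')\|_l^2\le\sum_{j'=j_0}^j\lambda_{j'}^{-1/50}$.
\item[(P4)] At time $t_j'$ we have $\sum_{\K_j}S_k\le2E_j$ and $\sum_{\K_{j+1}}S_k=e_{j+1}E_{j+1}$, with $|e_{j+1}-e_j|\le Cj^{-2}$. Moreover there is $\beta_j\in\mathbb C$ such that
$$|\beta_j|\sum_{\K_{j+1}}|\zeta_k|^2=e_{j+1}E_{j+1},\qquad\sum_{\K_{j+1}}\bigl|B_k-\beta_j|\zeta_k|^2\bigr|\le j^{-2}E_{j+1}.$$
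\item[(P5)] $\sigma(t_j')=L_j+3d_j+O(E_j)$.
\end{enumerate}
For $j=j_0-1$, the statements in (P4) about $\K_{j_0}$ hold by construction, with $e_{j_0}=g_{j_0}^2$. Therefore $e_j\in[0.92,1.08]$ throughout the induction. From (P2) we deduce that, outside the windows,
\begin{equation}\label{pre}
|b(k;t,0)|\le l^{-9}\qquad\text{for }k\in\K_l,\ t\le t_{l-1}.
\end{equation}

\begin{lemma}\label{lem:silent}
Assume that the parts of (P1) and (P2) that concern $[0,\bar t]$ hold, including the integral bound for an unfinished window. Then the following holds on $[0,\bar t]$.
\begin{enumerate}
\item[(1)] The function $\sigma^r=\sigma-\sum_l\sigma_l$ satisfies
$$|\sigma^r(0)-L_{j_0-1}|\le E_{j_0},\qquad|(\sigma^r)'-1|\le10^{-7},\qquad|(\sigma^r)''|\le C .$$
\item[(2)] Let packet $l$ be spent, with $\sum S_k^*\le1$ and $\|Y\|_l\le1$. Then
$$\sigma_l^r=\sigma_l-\frac12\sum_{\K_l}S_k^*(\hat S_k+\Rea Y_k)$$
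satisfies $|\partial_t^p\sigma_l^r|\le C\lambda_l^{p-3/2}$ for $p=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{crude}), between any two times we have
$$\|\T\|\le2e^{\Gamma(\xi)},\qquad\Gamma(\xi)=\sum_jQ_j\min\{1,|\xi|/\lambda_j\}.$$
Here $\Gamma(\xi)\le\varphi(|\xi|)/10$, and $\Gamma(\xi)\le Q_l^2$ for $|\xi|\le2\lambda_l$.

Extend the formula for $\zeta_k$ from $\K_l$ to all $k\in\mathbb Z$. By the decay of $\hat\phi$, this changes each of the sums over $\K_l$ below by $O(\exp(-5^l))$. We may therefore apply Poisson's formula to them. Note also that the first two time derivatives of $(a+\bar b)^2$ are quadratic in the entries of $\T$, with coefficients $O(\xi)$ and $O(\xi^2)$ respectively.

(1) We split $u$ into the solutions of the linear equation with data $\mathbf v$ and $\mathbf w$.

The contribution of $\mathbf v$ to $\sigma$ has a bounded second derivative. Its value and its slope at $t=0$ are $L_{j_0-1}+O(\rho)$ and $1+O(\rho)$.

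The cross terms are $o(E_{j_0})$ in $C^2$, because $\varphi(\lambda_l/2)\ge e^{\sqrt l}\gg Q_l^2$.

By (\ref{split}), the contribution of packet $l$ is $\sigma_l+\frac12\Rea\sum\zeta_k^2(a+\bar b)^2$. Here $\zeta_k^2$ is a constant times $(-1)^k\hat\phi(s_{l-1}(k-\lambda_l))^2$. The spectrum of the summand lies within distance $10T_0$ of $\pi$. Hence the sum and its first two derivatives are $O(\exp(-5^l))$.

(2) By (\ref{split}),
$$\sigma_l^r=\frac12\Rea\sum_{\K_l}B_k(t_{l+1})(a+\bar b)^2,$$
where $a$ and $b$ refer to $[t_{l+1},t]$. Since $t-t_{l+1}\le1.1s_{l+1}$, the spectrum of $(a+\bar b)^2$ lies in $[-s_l/20,s_l/20]$.

Let $l_0=\max\{j_0,\lceil l/9\rceil\}$. By (P2), the windows before $I_{l_0}$ change $(S_k,B_k)$ by $O(\lambda_l^{-3/2}|\zeta_k|^2)$. Hence
$$B_k(t_{l+1})=2a^\circ b^\circ|\zeta_k|^2+O(\lambda_l^{-3/2}S_k^*),$$
where $a^\circ$ and $b^\circ$ refer to $[t_{l_0},t_{l+1}]$. For $l=j_0$ we start instead from the window of length zero. The remainder contributes $O(\lambda_l^{p-3/2})$, since $|a|^2\le\hat S_k\le1+|Y_k|$.

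The windows in $[t_{l_0},t_{l+1}]$ have total length $o(s_l)$, because $E_{l_0}\le s_l^{10/9}$. Write the transfer matrix as a product over windows and gaps. We see that the spectrum of $a^\circ b^\circ|\zeta_k|^2$ lies within distance $10^{-3}s_{l-1}+o(s_l)$ of the numbers
$$2\ell_l+2\sum_{j<l}\epsilon_j\ell_j+2\epsilon s_{l-1},\qquad\epsilon_j,\epsilon\in\{0,\pm1\}.$$
If $\epsilon_j\ne0$ for some $j\le l-2$, the first such term dominates, and the modulus exceeds $s_{l-2}$. Otherwise, by (P1), the point of the spectrum lies within distance $0.11s_l$ of $2s_l+2s_{l-1}\mathbb Z$.

In both cases it stays at distance at least $s_l$ from $2\pi\mathbb Z$. So the main term vanishes by Poisson's formula, up to $O(\exp(-5^l))$.
\end{proof}

We group the quiet contributions into
$$\sigma^e=\sigma^r+\sum_{l\text{ spent}}\sigma_l^r+\sum_{l\text{ dormant}}\sigma_l .$$
As long as $|a(k;t,0)|\le2$ on the dormant bands, Lemma~\ref{lem:silent} gives
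\begin{equation}\label{ext}
|(\sigma^e)'-1|\le2\cdot10^{-7},\qquad(\sigma^e)'\text{ is $\tfrac13$-H\"older continuous with constant }C,
\end{equation}
on every interval in which no packet changes its status.

\subsection{Crossing a window}

Assume (P1)--(P5) up to $j-1$. We omit the index $j$ from $\lambda,n,D,d,E,\eta$, and we let $f=f_n$.

We write $X\lesssim Y$ if $|X|\le\lambda^{o(1)}Y$. A quantity is \emph{negligible}, and is denoted by $\negl$, if it is $O(Q_j^{-N})$ for every $N$. Every fixed positive power of $s_j$ or of $1/\lambda$ is negligible.

\step{Step 1. Free motion}
After time $t_{j-1}'$ we have $c=1$ as long as $L_{j-1}+2d_{j-1}<\sigma<L_j-2d$. For $j=j_0$ there is no lower constraint.

Consider the clock
$$\varsigma=\sigma-\frac12\Rea\sum_{\K_{j-1}\cup\K_j}B_k .$$
It differs from $\sigma$ by $O(E_{j-1})$, which is much smaller than $d_{j-1}$ and $d$. By (P3), (\ref{pre}) and (\ref{ext}) we have $|\varsigma'-1|\le10^{-6}$.

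By (P5), the motion remains free until $\varsigma=L_j-5d/2$. We define $t_j$ by $\varsigma(t_j)=L_j-3d$. The bound on $\ell_{j-1}$ in (P1) follows.

Now packet $j-1$ is spent. By (P4), Poisson's formula and (\ref{auto}), the pump satisfies at time $t_j$
\begin{equation}\label{echo}
\sum_{\K_j}S_k=e_jE,\qquad\Bigl|\sum_{\K_j}B_k\Bigr|=e_jE\bigl(\mathcal A(2\ell_{j-1}/s_{j-1})+O(j^{-2})\bigr)=e_jE(\gamma+O(j^{-2})).
\end{equation}

\step{Step 2. Bootstrap assumptions}
Let $\tau=\pi/\lambda$, and let $\delta$ be the difference operator with step $\tau$. For spent modes we set
$$\epsilon_k=1-e^{-2ik\tau},\qquad Z_k=\delta^2Y_k/\epsilon_k^2 .$$
Here $|\epsilon_k|\asymp k/\lambda$, since $k\le\lambda/3$. We have $Z_k=Y_k$ whenever $q$ has vanished for a time $2\tau$. This is the case at the beginning of the window, and we use differences from time $t_j+2\tau$ on.

We work on an interval $[t_j,\bar t]$ of length at most $7d$ on which
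\begin{equation}\label{boot}
\begin{gathered}
|\sigma-L_j|\le5d,\qquad\int(|c'|+\lambda|q|)\le Q_j,\qquad\sum_{\K_j\cup\K_{j+1}}S_k\le2E,\\
|a(k;t,0)|\le2\ \text{ on dormant bands},\qquad\|Y\|_l\le1,\quad\|Z\|_l\le2\lambda_l^{-5/4}\quad(l<j).
\end{gathered}
\end{equation}
All these quantities are continuous in time. In Steps 3--5 we improve each inequality, up to a time $t_j'$ defined in Step 4. It follows that (\ref{boot}) holds on $I_j$.

Under (\ref{boot}) we have $q=-\eta f((\sigma-L_j)/d)$. Thus $q$ and the first three derivatives of $m$ at $\sigma(t)$ are $\lesssim\lambda^{-1}$.

Let $\sigma^a=\sigma_j+\sigma_{j+1}$. The pairs $(S_k,B_ke^{-2i\lambda t})$ for the pump, and $(S_k,B_ke^{-2in\lambda t})$ for the target, solve linear systems whose coefficients are $\lesssim1$. The $\delta$-differences of these coefficients are $\lesssim|\delta\sigma|$. Since $e^{2i\lambda t}$ has period $\tau$,
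\begin{equation}\label{act}
\delta\sigma^a\lesssim\lambda^{-1},\qquad\delta^2\sigma^a\lesssim\lambda^{-1}(\lambda^{-1}+\sup|\delta\sigma|).
\end{equation}

\step{Step 3. Spent packets}
Integrating (\ref{SB}) over one step gives $\delta Y_k=\epsilon_kY_k+J_k$, where
$$J_k(t)=ik\int_0^\tau e^{2ik(s-\tau)}\bigl(q(Y_k+\hat S_k)\bigr)(t-s)\,ds .$$
Hence $\delta Y=\epsilon Z-\delta J/\epsilon$ and $Y=Z-J/\epsilon-\delta J/\epsilon^2$.

From (\ref{SB}) we have $\|\delta\hat S\|_l\lesssim\lambda^{-1}$. Since $k\tau\le C|\epsilon_k|$, we also have
$$\|J/\epsilon\|_l\lesssim\lambda^{-1},\qquad\|\delta J/\epsilon\|_l\lesssim\lambda^{-1}\sup\bigl(\lambda^{-1}+|\delta\sigma|+\|\delta Y\|_l\bigr).$$
Furthermore $\|\epsilon Z\|_l\le C/\lambda$, and $\delta\sigma\lesssim\lambda^{-1}+\max_l\|\delta Y\|_l$ by (\ref{ext}) and (\ref{act}). Absorbing the small terms, we obtain
\begin{equation}\label{first}
|\delta\sigma|+\|\delta Y\|_l+\|Y-Z\|_l\lesssim\lambda^{-1},\qquad|\delta q|+\|\delta^2\hat S\|_l\lesssim\lambda^{-2}.
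\end{equation}

Let $\mathcal Z_l=\sum_{\K_l}S_k^*\epsilon_k^2Z_k$, so that $|\mathcal Z_l|\le C\lambda^{-2}\lambda_l^{3/4}$. By (\ref{ext}), (\ref{act}) and (\ref{first}),
$$\delta^2q=m'(\sigma)\Bigl[\frac12\Rea\sum_{l'<j}\mathcal Z_{l'}+O(\lambda^{-4/3+o(1)})\Bigr].$$
Applying $\delta^2$ to the equation for $Y_k$, we find
\begin{equation}\label{Z}
Z_k'=ik(2+q)Z_k+\frac{ik}{\epsilon_k^2}\,\delta^2q\cdot(Y_k+\hat S_k)(t-2\tau)+\mathcal R_k,\qquad\|\mathcal R\|_l\lesssim\frac1{\lambda\lambda_l}.
\end{equation}

The first term does not change $\|Z\|_l$. The contribution of $\mathcal Z_{l'}$ to the derivative of $\lambda_l^{5/2}\|Z\|_l^2$ is
$$\lesssim(\lambda_l/\lambda)^{1/4}(\lambda_{l'}/\lambda)^{3/4}.$$
The remaining terms contribute $\lesssim\lambda^{-1/12}$. Thus every contribution is $\lesssim\lambda^{-1/40}$, except those for which both $\lambda_l$ and $\lambda_{l'}$ exceed $\lambda^{0.9}$.

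For such $l$ and $l'$ we may replace $Y_k+\hat S_k$ by $1$, and $k/|\epsilon_k|^4$ by its value at $k=\lambda_l$. The relative error is $\lesssim\lambda^{-0.9}$. The contribution to the derivative of $\|Z\|_l^2$ becomes
$$\frac{\lambda_l\,m'(\sigma)}{|\epsilon_{\lambda_l}|^4}\Rea\mathcal Z_{l'}\Ima\mathcal Z_l=\frac{\lambda_l\,m'(\sigma)}{2|\epsilon_{\lambda_l}|^4}\Ima\bigl(\mathcal Z_l\mathcal Z_{l'}+\mathcal Z_l\overline{\mathcal Z_{l'}}\bigr).$$
The last product disappears when $l=l'$. All the other products oscillate, with frequencies $\omega=2(\lambda_l\pm\lambda_{l'})$ such that $|1-e^{i\omega\tau}|\ge\lambda^{-0.1}/C$.

By (\ref{Z}), the function $\mathcal Z_le^{-2i\lambda_lt}$ and its derivative are $\lesssim\lambda^{-5/4}$. Also $\delta(m'(\sigma))\lesssim\lambda^{-2}$ and $\lambda_l/|\epsilon_{\lambda_l}|^4\le C\lambda^{1.4}$. By (\ref{shift}), the time integral of each product is
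$$\lesssim\lambda^{1.4}\,\lambda^{0.1}\,\lambda^{-2-5/2}=\lambda^{-3}.$$

Altogether $\lambda_l^{5/2}\|Z\|_l^2$ increases by at most $\lambda^{-1/50}$. Together with (\ref{first}), this improves the last two bounds in (\ref{boot}). It also gives (P3), because $Z=Y$ at the end of the window.

\step{Step 4. The form of $\sigma$}
We claim that $\sigma-\sigma^a$ is affine up to $O(d^{5/4})$. For $\sigma^e$ this follows from (\ref{ext}). For the spent packets, $\hat S$ varies by $\lesssim\lambda^{-1}$ in norm, and we distinguish two cases.
\begin{itemize}
\item If $\lambda_l\ge1/d$, then $\|Y\|_l\le2\lambda_l^{-5/4}+\lambda^{-1+o(1)}$. These terms sum to $O(d^{5/4})$.
\item If $\lambda_l<1/d$, then by (\ref{SB}) $Y$ differs from its free evolution by $\lesssim\lambda^{-1}$. The first two derivatives of the free evolution are $O(\lambda_l^{-1/4})$ and $O(\lambda_l^{3/4})$.
\end{itemize}
This proves the claim. The slope $V$ is determined by the state at time $t_j$, and $|V-1|\le10^{-6}$. We set
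$$y=-3+V(t-t_j)/d,\qquad t_j'=t_j+6d/V .$$

By (\ref{SB}), the derivative of $\sum_{\K_j\cup\K_{j+1}}S_k$ is $-q\sigma'+q(\sigma-\sigma^a)'$. The first term is the derivative of a function of $\sigma$ that is $\lesssim\lambda^{-1}$. The second is $\lesssim\lambda^{-1}$, by Step 3. So this sum varies by $\lesssim\lambda^{-1}$.

Let $\theta=2\lambda t$, and define
$$x_0=\frac1E\sum_{\K_j}S_k,\quad w_0=\frac{e^{-i\theta}}E\sum_{\K_j}B_k,\quad x_1=\frac1E\sum_{\K_{j+1}}S_k,\quad w_1=\frac{e^{-in\theta}}E\sum_{\K_{j+1}}B_k .$$
With $Y_\theta$ and $\Psi$ as in Lemma~\ref{lem:capture}, we have obtained
\begin{equation}\label{form}
\sigma=L_j+d(Y_\theta+\negl),\qquad q=-\eta(\Psi+\negl),\qquad c'=-2\lambda\eta(\partial_\theta\Psi+\negl).
\end{equation}
The last formula uses $\sigma'=-\lambda E\,[\Ima(w_0e^{i\theta}+nw_1e^{in\theta})+\negl]$.

Since $\lambda\eta d\le CD\Lambda_j$, we deduce that $\int(|c'|+\lambda|q|)\le\Lambda_j^2$. The first line of (\ref{boot}) is improved, and (P1) and (P5) follow. We also have $q=0$ for $|y|\ge5/2$, and the time derivatives of $w_0$ and $w_1$ are at most $\Lambda_j^2/d$.

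\step{Step 5. Dormant packets}
Let $k\in\K_l$ with $l\ge j+2$. We apply Lemma~\ref{lem:lin}(1), with $P\le\Lambda_j^2$.

Suppose first that $\lambda_l>\lambda^{1.1}$. By (\ref{boot}) and the bound on $\T$ in the proof of Lemma~\ref{lem:silent}, the coordinates of $u$ satisfy $\sum_e\xi_e^p|z_e|^2\lesssim\lambda^p$ for $p\le3$. Hence $\sigma^{(p)}\lesssim\lambda^p$ and $c^{(p)}\lesssim\lambda^{p-1}$ for $1\le p\le3$.

One integration by parts gives $G^*\lesssim\lambda/k$. Two give $G(t_j')\lesssim(\lambda/k)^2$, since there are no boundary terms. This proves (P2) in this case.

Suppose now that $\lambda_l\le\lambda^{1.1}$. Write $k=p\lambda-\Omega$ with $p=n_j\cdots n_{l-1}$. The recursion for the frequencies gives
$$\frac{p\,\Delta_{j+1}}{2n_jn_{j+1}}\le\Omega\lesssim p\lesssim\lambda^{0.1}.$$
By (\ref{form}), up to a negligible error and a constant phase, $G(t)$ is the integral of $\mathcal F(t)e^{-2ikt}$, where
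$$\mathcal F=\frac{\lambda\eta}2\,\partial_\theta\Psi\,\exp\Bigl(-2ik\int_{t_j}^t(\sqrt c-1)\Bigr).$$

If $j$ is even, then $p\ge100n^2$. We freeze $y$, $w_0$, $w_1$ and the slow phases on each interval of length $\tau$, at a negligible cost. Then (\ref{fourier}) gives $G^*\le\Lambda_j^2D^{-99n}+\negl$.

If $j$ is odd, we use the large detuning of the next stage. We have $|\mathcal F|\le\Lambda_j^2/d$, $|\delta\mathcal F|\le p\tau\Lambda_j^5/d^2$ and $|1-e^{2ik\tau}|\ge\Omega\tau$. Moreover $\Delta_{j+1}d\ge\Lambda_{j+1}/D_{j+1}\ge\Lambda_j^{79}$. By (\ref{shift}), $G^*\le\Lambda_j^6/(\Delta_{j+1}d)+\negl$.

In both cases $G^*\le\Lambda_j^{-5/2}$, and (P2) follows. The bound $|\tilde b|\le2G^*$, together with (\ref{pre}), improves the remaining inequality in (\ref{boot}). The bootstrap is closed.

\step{Step 6. The transfer of energy}
We sum (\ref{SB}) over the two bands. In the variable $t$,
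\begin{align*}
\dot w_0&=i\lambda q(w_0+x_0e^{-i\theta}),&\dot x_0&=\lambda q\Ima(w_0e^{i\theta}),\\
\dot w_1&=-2i\Delta_jw_1+in\lambda q(w_1+x_1e^{-in\theta}),&\dot x_1&=n\lambda q\Ima(w_1e^{in\theta}).
\end{align*}
The errors are $O(s_j^{-2}x_0)$ in the first line and $O(s_j^{-2}x_1)$ in the second, and $s_j^{-2}d$ is negligible.

We replace each unknown by its mean over $[t-\tau,t]$. Over such an interval, the relative variation of each of the pairs $(x_0,w_0)$ and $(x_1,w_1)$ is $\lesssim\lambda^{-1}$. The means in $\theta$ of $\Psi e^{-i\theta}$ and $\Psi e^{-in\theta}$ are $\Phi_0/(2D)$ and $\Phi_1/(2D)$. Moreover $n\lambda\eta=32D\Delta_j$.

By (\ref{form}), the averaged functions solve (\ref{avg}) in the variable $y$, with $\Lambda=8\Delta_jd/V$. The errors are negligible in the first line, and are negligible multiples of $x_1$ in the second.

The hypotheses of Lemma~\ref{lem:capture} on the pump follow from (\ref{echo}). Those on the target follow from (\ref{adm}), (\ref{pre}), $D\ge j^3$ and $S_k\ge|\zeta_k|^2$. Since $x_*=\mu e_j+O(j^{-2})$ and $C_n/D\le j^{-2}$, we obtain
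$$\sum_{\K_{j+1}}S_k(t_j')=E\bigl(\mu e_j+O(j^{-2})\bigr).$$
This is the energy statement in (P4). We also obtain $x_1(t_1)\le2\Lambda^2x_1(t_2)$ for $t_1\le t_2$ in $I_j$.

\step{Step 7. The shape of the new packet}
Let $\T_k(t)=\T(k;t,t_j)$, and let $\T_*=\T_{\lambda_{j+1}}$, with entries $a_*$ and $b_*$. For $k\in\K_{j+1}$, the generators of $\T_k$ and $\T_*$ differ by $O(s_j^{-2})$.

As long as $\|\T_k-\T_*\|\le\|\T_*\|/2$ for all these $k$, (\ref{pre}) gives $x_1(t)\asymp x_1(t_j)|a_*(t)|^2$. By Step 6, Lemma~\ref{lem:lin}(2) then applies with $M=C\Lambda$. Duhamel's formula yields
$$\|\T_k(t)-\T_*(t)\|\le Q_j^3s_j^{-2}d\,\|\T_*(t)\|=\negl\cdot\|\T_*(t)\| .$$
By continuity this holds on the whole of $I_j$. Using (\ref{pre}) again, at time $t_j'$ we have
$$(S_k,B_k)=|\zeta_k|^2\bigl[(|a_*|^2+|b_*|^2,\,2a_*b_*)+O(j^{-9}|a_*|^2)\bigr].$$
Step 6 and (\ref{adm}) imply that
\begin{equation}\label{growth}
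|a_*(t_j')|^2\ge e^{j^2/2}.
\end{equation}
In particular $2|a_*b_*|/(|a_*|^2+|b_*|^2)=1-\negl$. The last part of (P4) follows, with $\beta_j$ a positive multiple of $a_*b_*$. The induction is complete.

\subsection{Proof of the main results}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By (P1), every window is contained in $[0,T_0]$. Since $c\in C^1([0,T_0])$, estimate (\ref{crude}) bounds $\T(\xi;t,s)$ uniformly for $\xi\in\mathbb R$ and $s,t\in[0,T_0]$. This contradicts (\ref{growth}) as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $g_l=1$ for every $l$. Choose $j_0$ so large that Proposition~\ref{prop:key} applies, and that $T_0$, $\|m-1\|_{C^r}$ and $\|\mathbf w\|_{\Hs_0}$ are at most $\varepsilon$ after undoing the initial rescaling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Let the $g_l$ be independent standard Gaussian variables. Let $\mathbf v$ be an independent centered Gaussian vector with full support in $\G$, and let $\mathbb P$ be the law of $\mathbf w+\mathbf v$.

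The series defining $\mathbf w$ converges almost surely in every $\Hs_\alpha$, so $\mathbb P$ is a centered Gaussian measure on $\Hs_\infty$. It has full support because $\G$ is dense in $\Hs_\infty$.

The conditions in (\ref{adm}) are independent and each has positive probability. The probabilities that they fail are summable. Hence the datum is admissible with positive probability, and Proposition~\ref{prop:key} gives $\mathbb P(T\le\varepsilon)>0$.

For the last statement, take $g_l=1$ and the law of $\mathbf w+\mathbf v^*+\kappa\mathbf v$, with $\kappa>0$ small.
\end{proof}

\end{document}
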